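# Continuous families of homogeneous Einstein metrics on Stiefel manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a compact homogeneous space $G/H$ can carry a continuum of pairwise non-homothetic $G$-invariant Einstein metrics. This answers the general finiteness problem for compact homogeneous Einstein metrics in the negative. The examples are real, complex and quaternionic Stiefel manifolds, and the number of parameters can be arbitrarily large.

## 1. Introduction

*Does a compact homogeneous space $G/H$ carry only finitely many $G$-invariant Einstein metrics, up to isometry and scaling?*

This question is recalled in the introduction of Arvanitoyeorgos–Dzhepko–Nikonorov [ADN]. It is Open Problem 1.1 in Jablonski's survey [Ja], which names it, together with the Alekseevskii conjecture, as one of the two driving questions on homogeneous Einstein spaces. The main known results are as follows.

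- Böhm, Wang and Ziller [BWZ] proved that the moduli space has finitely many components, each compact. They conjectured finiteness when the isotropy summands are pairwise inequivalent. Bettiol and Friedman [BF] proved that conjecture under a genericity condition.
- Finiteness is known in low dimensions by classification; see [Ja], and Gu–Qi [GQ] for $S^3\times S^3$.
- Wang and Ziller [WZ] found infinitely many homogeneous Einstein metrics on $S^2\times S^3$, but these belong to infinitely many different transitive actions.
- On a fixed $G/H$, only finite lower bounds were known. On Stiefel manifolds, Sagle [Sa] and Jensen [Je] found the first two metrics. The paper [ADN] shows that every finite lower bound is attained on a suitable Stiefel manifold, and further metrics are constructed in [ASS]. D'Atri and Ziller [DZ] obtained arbitrarily large finite numbers on Lie groups.

As Böhm and Kerr note [BK], no compact $G/H$ was known to carry infinitely many non-isometric invariant Einstein metrics of unit volume and positive scalar curvature. We construct such spaces.

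Let $\mathbb K=\mathbb R,\mathbb C$ or $\mathbb H$, and let $G=SO(n),SU(n)$ or $Sp(n)$ respectively. The Stiefel manifold $V_k(\mathbb K^n)$ of orthonormal $k$-frames is
$$SO(n)/SO(n-k),\qquad SU(n)/SU(n-k),\qquad Sp(n)/Sp(n-k).$$

**Theorem.** *Let $q\ge2$ and $k\ge 24q$. For all sufficiently large $n$, the manifold $V_k(\mathbb K^n)$ carries a real-analytic family of $G$-invariant Einstein metrics*
$$g_R,\qquad R\in SO(3)^{q-1},$$
*all with the same positive Einstein constant and the same volume. For each $R$, there are only finitely many $R'$ such that $g_{R'}$ is isometric to $g_R$.*

Since the Einstein constants agree, homothetic members of the family are isometric. Thus $SO(n)/SO(n-48)$ has a three-parameter family of geometrically distinct invariant Einstein metrics for every large $n$. In general we obtain $3(\lfloor k/24\rfloor-1)$ parameters.

Stiefel manifolds have equivalent isotropy summands, so the conjecture of [BWZ] for inequivalent summands remains open. The Theorem shows that its hypothesis cannot be dropped, even when metrics are counted up to isometry. We do not estimate how large $n$ must be.

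**Outline of the proof.** Choose an orthonormal real basis in each coordinate line of $\mathbb H^q$. The relative position of these bases is the parameter $R$.

1. To each $R$ we attach a class of metrics that is closed under the operations occurring in the Einstein equation. Within this class the equation does not depend on $R$ (§3).
2. We solve the equation for large $n$ by the implicit function theorem, shrinking a subalgebra $\mathfrak{su}(2)^{4q+1}$ (§4).
3. We recover $R$, up to finitely many choices, from the isometry class of the solution (§5).

Shrinking a subalgebra is the idea behind the metrics of [Je, DZ, ADN]. There the subalgebra acts by isometries, whereas here it is essential that it does not. Step 1 is in the spirit of association schemes having the same parameters, and of "accidental symmetries" in field theory. Step 2 uses Laplace eigenfunctions whose eigenvalue is twice the Einstein constant, as do Koiso's infinitesimal deformations of products [Ko].

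## 2. The Einstein equation

Write $\mathrm U_k$ for $O(k)$, $U(k)$ or $Sp(k)$, and $\mathfrak n=\mathfrak u_k$ for its Lie algebra. Put
$$d=\dim_{\mathbb R}\mathbb K,\qquad l=n-k\ge2,\qquad m=dl,\qquad \kappa=d(k+2)-4 .$$
For matrices over $\mathbb K$, $\operatorname{tr}$ is the real part of the trace and $\langle X,Y\rangle=\operatorname{tr}X^*Y$. For real endomorphisms of subspaces of $\mathfrak n$ we write $\operatorname{Tr}$ and $\operatorname{Det}$.

Give $\mathfrak u_n$ the inner product $Q(X,Y)=-\frac12\operatorname{tr}XY$. The tangent space of $V_k(\mathbb K^n)=\mathrm U_n/\mathrm U_l$ is $\mathfrak n\oplus\mathfrak p$, where $\mathfrak p=\mathbb K^{k\times l}$ is the off-diagonal block and $Q(x,x)=\operatorname{tr}x^*x$ on $\mathfrak p$.

The group $\mathrm U_l$ acts trivially on $\mathfrak n$. It has no fixed vectors in $\mathfrak p$, and its commutant there consists of left multiplications by $k\times k$ matrices. So the $\mathrm U_n$-invariant metrics are exactly
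$$g_{A,B}(X+x,X+x)=Q(AX,X)+\operatorname{tr}(x^*Bx),$$
where $A$ is a positive symmetric endomorphism of $\mathfrak n$ and $B$ is a positive Hermitian $k\times k$ matrix. These metrics are in particular $G$-invariant.

Let $s(A)$ be the scalar curvature of the left-invariant metric $A$ on $\mathrm U_k$. Define symmetric endomorphisms of $\mathfrak n$ by
$$N_BX=B^{-1}XB^{-1},\qquad M_BX=BXB^{-1}+B^{-1}XB-2X .$$

**Lemma 1.** *The metric $g=g_{A,B}$ satisfies $\operatorname{Ric}=mg$ if and only if $(A,B)$ is a critical point of*
$$
\begin{aligned}
F(A,B)={}&\tfrac1m s(A)+\log\operatorname{Det}A-\tfrac12\operatorname{Tr}(AN_B)-\tfrac12\operatorname{Tr}(A^{-1}M_B)\\
&+m\operatorname{tr}(B^{-1}+\log B-1)+\kappa\operatorname{tr}B^{-1}.
\end{aligned}\tag{1}
$$

*Proof.* For a $g$-orthonormal basis $v_i$, the scalar curvature is [Be, 7.39]
$$S=-\tfrac12\sum_i\operatorname{Kill}(v_i,v_i)-\tfrac14\sum_{i,j}\big|[v_i,v_j]_{\mathfrak n\oplus\mathfrak p}\big|_g^2. \tag{2}$$
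We have $[X,x]=Xx$ and $[\mathfrak p,\mathfrak p]\subset\mathfrak u_k\oplus\mathfrak u_l$. Left multiplication by a matrix $T$ on $\mathfrak p$ has real trace $m\operatorname{tr}T$. The Killing form of $\mathfrak u_n$ equals $\operatorname{Kill}_{\mathfrak n}-2mQ$ on $\mathfrak n$ and $-2(m+\kappa)Q$ on $\mathfrak p$.

For $X\in\mathfrak n$ and a $g$-orthonormal basis $x_j$ of $\mathfrak p$,
$$\sum_j|Xx_j|_g^2=m\operatorname{tr}(X^*BXB^{-1})=m\,Q\big(X,(M_B+2)X\big),$$
$$\sum_{i,j}Q(X,[x_i,x_j])^2=m\operatorname{tr}(X^*B^{-1}XB^{-1})=2m\,Q(X,N_BX).$$
Substituting in (2) gives
$$S=s(A)+m(m+\kappa)\operatorname{tr}B^{-1}-\tfrac m2\operatorname{Tr}(AN_B)-\tfrac m2\operatorname{Tr}(A^{-1}M_B).$$

On invariant metrics $dS(\dot g)=-\langle\operatorname{Ric},\dot g\rangle_g$. Hence $\operatorname{Ric}=mg$ if and only if $g$ is critical for $S+m\log\det_Q g$. Since $\log\det_Qg=\log\operatorname{Det}A+m\operatorname{tr}\log B$, this function is $mF$ plus a constant. ∎

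Formula (1) makes sense for every real $m>0$, and its domain does not depend on $m$. It is invariant under the action
$$u\cdot(A,B)=(\operatorname{Ad}_uA\operatorname{Ad}_u^{-1},\,uBu^{-1}),\qquad u\in \mathrm U_k, \tag{3}$$
which is induced by right multiplication on frames.

## 3. Classes of metrics with the same Einstein equation

Let $V=\mathbb H^q=V_1\oplus\dots\oplus V_q$, regarded as a real Euclidean space, and let $\mathbf i_1,\mathbf i_2,\mathbf i_3$ be the quaternion units. Let $L\subset O(V)$ be generated by the permutations of coordinates and the maps
$$(v_1,\dots,v_q)\mapsto(u_1v_1\bar u,\dots,u_qv_q\bar u),\qquad u,u_1,\dots,u_q\in Sp(1).$$

Identify $SO(3)$ with $\operatorname{Aut}\mathbb H$. For $R=(R_2,\dots,R_q)\in SO(3)^{q-1}$, put $R_1=1$. Let $E_R$ be the orthonormal basis of $V$ consisting of the vectors $1,R_a\mathbf i_1,R_a\mathbf i_2,R_a\mathbf i_3$ in each $V_a$. Define
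$$\chi_R=\sum_{e\in E_R}e\otimes e\otimes e\otimes e .$$
This tensor is not $L$-invariant, because $\chi_R(v,v,v,v)$ is not constant on the unit sphere of $V_1$.

Let $Z=\mathbb Rz_0\oplus\mathbb Rz_1\oplus\mathbb H$, an orthogonal sum with $z_0,z_1$ unit vectors. Write $z_2=1\in\mathbb H\subset Z$. As $\dim V\otimes Z=24q$, we may identify
$$\mathbb R^k=(V\otimes Z)\oplus Z',\qquad Z'=\mathbb R^{k-24q},\qquad W=\mathbb K^k=\mathbb R^k\otimes\mathbb K .$$
All tensor products are over $\mathbb R$. The group
$$\Lambda=L\times\operatorname{Aut}\mathbb H\times\operatorname{Aut}_{\mathbb R}\mathbb K$$
acts orthogonally on $W$. Its three factors act on $V$, on $\mathbb H\subset Z$, and on $\mathbb K$, respectively. It normalizes the $\mathbb K$-matrices, and the matrices fixed by its last factor are the real ones.

Let $\mathcal Z$ be the space of tensors in $(Z\otimes\mathbb K)^{\otimes4}$ fixed by the last two factors of $\Lambda$. Set
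$$\mathcal T_R=(W^{\otimes4})^\Lambda\ \oplus\ (\chi_R\otimes\mathcal Z)\ \subset W^{\otimes4}.$$
For parameters $R,R'$, let $\iota:\mathcal T_R\to\mathcal T_{R'}$ be the linear isomorphism that fixes the first summand and sends $\chi_R\otimes\zeta$ to $\chi_{R'}\otimes\zeta$.

By a *double contraction* of two 4-tensors we mean the contraction of two indices of the first with two indices of the second.

**Lemma 2.**

(a) *$\mathcal T_R$ is closed under permutations of indices and under double contractions, and $\iota$ commutes with these operations.*

(b) *Contracting two indices of $T\in\mathcal T_R$ with a $\Lambda$-invariant 2-tensor gives a $\Lambda$-invariant 2-tensor. The result is the same for $T$ and $\iota T$.*

*Proof.* Let $\delta$ and $\delta_a$ be the metric tensors of $V$ and $V_a$. The group $L$ is transitive on the union of the unit spheres of the $V_a$.

The stabilizer of a unit vector $e\in V_a$ acts as $SO(3)$ on $V_a\cap e^\perp$. It acts as $SO(4)$ on each of the other lines, changes their signs independently, and permutes them. Its invariant 2-tensors are therefore spanned by $e\otimes e$, $\delta_a$ and $\delta$. In particular, $(V^{\otimes2})^L=\mathbb R\delta$.

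It follows that, for $\tau\in(V^{\otimes4})^L$ and every unit vector $e\in V_a$,
$$\tau(\cdot,\cdot,e,e)=t_1\,e\otimes e+t_2\,\delta_a+t_3\,\delta .$$
By transitivity, the constants $t_i$ depend only on $\tau$. The double contraction of $\tau$ with $\chi_R$ is thus
$$\sum_{e\in E_R}\tau(\cdot,\cdot,e,e)\otimes e\otimes e=t_1\chi_R+t_2\sum_a\delta_a\otimes\delta_a+t_3\,\delta\otimes\delta. \tag{4}$$
The last two terms are $L$-invariant, and no coefficient depends on $R$. Also, $\chi_R$ is totally symmetric, its double contraction with itself is $\chi_R$, and its contraction with $\delta$ is $\delta$.

Now decompose a $\Lambda$-invariant tensor on $W$ according to which indices lie in $V\otimes Z\otimes\mathbb K$ and which lie in $Z'\otimes\mathbb K$. Components with an odd number of $V$-indices vanish, since $-1\in L$. Each other component is a sum of products of an $L$-invariant tensor on $V$ with an invariant tensor on the remaining factors.

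A contraction with $\chi_R\otimes\zeta$ is performed separately on $V$ and on the remaining factors. On $V$ it is given by (4) if the component has four $V$-indices. It is a fixed multiple of $\delta$ if there are two, and zero if there are none. Together with the properties of $\chi_R$ listed after (4), this proves both statements. ∎

Regard $\mathfrak n$ as a subspace of $\operatorname{End}_{\mathbb R}W=W\otimes W$. The induced inner product is a constant multiple of $Q$, so $\operatorname{End}\mathfrak n=\mathfrak n\otimes\mathfrak n\subset W^{\otimes4}$. Put
$$\mathcal A_R=\mathcal T_R\cap\operatorname{End}\mathfrak n,\qquad \mathcal H=\{\Lambda\text{-invariant Hermitian }k\times k\text{ matrices}\}.$$

Composition of endomorphisms is a double contraction, and the identity of $\mathfrak n$ is $\Lambda$-invariant. By Lemma 2, $\mathcal A_R$ is a unital algebra closed under transposition. Moreover $\iota:\mathcal A_R\to\mathcal A_{R'}$ is an algebra isomorphism preserving transposes and traces. Hence $\iota$ preserves the spectra of symmetric elements, and commutes with taking inverses, exponentials and spectral projections.

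Let $\mathcal M_R$ be the set of metrics $(A,B)$ with $A\in\mathcal A_R$ and $B\in\mathcal H$.

**Proposition 3.** *If $(A,B)$ is a critical point of $F|_{\mathcal M_R}$, then $(\iota A,B)\in\mathcal M_{R'}$ is a critical point of $F$, for every $R'$.*

*Proof.* It suffices to show that along $\mathcal M_R$ the Euclidean gradient of $F$ lies in $\mathcal A_R\times\mathcal H$ and is compatible with $\iota$.

For symmetric $A_1,A_2$ and a $Q$-orthonormal basis $U_i$ of $\mathfrak n$, define
$$A_1*A_2=\sum_{i,j}[A_1U_i,A_2U_j]\otimes[U_i,U_j],$$
viewed as an endomorphism through $Q$. A matrix product contracts one pair of indices. Expanding the two commutators therefore expresses $A_1*A_2$ as a fixed linear combination of four double contractions of $A_1$ with $A_2$. So $\mathcal A_R$ is closed under $*$ on symmetric elements, and $\iota$ preserves $*$.

The form $\operatorname{Tr}((A_1*A_2)A_3)$ is symmetric in its three arguments. By (2),
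$$s(A)=\tfrac12\operatorname{Tr}\big(A^{-1}(1*1)\big)-\tfrac14\operatorname{Tr}\big(A(A^{-1}*A^{-1})\big).$$
Consequently
$$\nabla_AF=\frac1{2m}A^{-1}\big(A*A^{-1}-1*1\big)A^{-1}-\frac1{4m}A^{-1}*A^{-1}+A^{-1}-\tfrac12N_B+\tfrac12A^{-1}M_BA^{-1}.$$
Since $N_B$ and $M_B$ are $\Lambda$-invariant, this lies in $\mathcal A_R$, and $\nabla_AF(\iota A,B)=\iota\nabla_AF(A,B)$.

The derivative of $\operatorname{Tr}(AN_B)+\operatorname{Tr}(A^{-1}M_B)$ in a direction $\dot B$ pairs $\dot B$ with a sum of 2-tensors. Each is obtained by contracting $A^{\pm1}$ with $B^{\pm1}$ and multiplying by powers of $B$. By Lemma 2(b), these tensors are $\Lambda$-invariant and unchanged by $\iota$. The other terms of $F$ that involve $B$ are $\Lambda$-invariant functions of $B$ alone. Thus $\nabla_BF(A,B)=\nabla_BF(\iota A,B)\in\mathcal H$. ∎

## 4. Solving the equation

In this section $R$ is fixed and omitted from the notation.

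### 4.1. Coordinates

Let $I_\mu$ be right multiplication by $\mathbf i_\mu$ on $V$. Let $J_\mu$ be right multiplication by $\mathbf i_\mu$ on $\mathbb H\subset Z$, extended by zero on $z_0,z_1$. Define real skew matrices, vanishing on $Z'$, by
$$X_{0\mu}=I_\mu\otimes z_0z_0^T,\qquad X_{e\mu}=ee^T\otimes J_\mu\quad(e\in E).$$

For each $\alpha\in\{0\}\cup E$, the three $X_{\alpha\mu}$ span a subalgebra $\mathfrak k_\alpha\cong\mathfrak{su}(2)$, with $[X_{\alpha1},X_{\alpha2}]=-2X_{\alpha3}$ and cyclically. These subalgebras are supported on mutually orthogonal subspaces. Put
$$\mathfrak k=\bigoplus_\alpha\mathfrak k_\alpha,\qquad \mathfrak r=\mathfrak k^\perp\subset\mathfrak n .$$

The orthogonal projection $P$ onto $\mathfrak k$ lies in $\mathcal A$. Indeed, the projection onto $\mathfrak k_0$ is $\Lambda$-invariant, and the projection onto $\bigoplus_e\mathfrak k_e$ is a constant multiple of $\chi\otimes\sum_\mu J_\mu\otimes J_\mu$. This also shows that $\iota P_R=P_{R'}$.

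We use four variables:

- a positive symmetric endomorphism $C\in P\mathcal AP$ of $\mathfrak k$;
- a matrix $\Phi\in\mathcal H$;
- a positive symmetric endomorphism $b\in(1-P)\mathcal A(1-P)$ of $\mathfrak r$;
- a map $\xi\in\mathcal X:=(1-P)\mathcal AP\subset\operatorname{Hom}(\mathfrak k,\mathfrak r)$.

With $\varepsilon=m^{-1/2}$, they define a point of $\mathcal M_R$ by
$$A=O\,(\varepsilon^2C^{-1}\oplus b)\,O^{-1},\qquad O=e^{\varepsilon(\xi-\xi^T)},\qquad B=e^{\varepsilon\Phi}. \tag{5}$$
Let $F_\varepsilon(C,\Phi,b,\xi)=F(A,B)-2(\dim\mathfrak k)\log\varepsilon$.

Write $\partial$ for the Lie algebra differential of $\mathfrak k$ with coefficients in $\mathfrak r$:
$$(\partial Y)(X)=[X,Y],\qquad \partial\xi(X,X')=[\xi X,X']+[X,\xi X']-\xi[X,X'] .$$
Let $X_i$ be an orthonormal basis of $\mathfrak k$ for the metric $C^{-1}$. Put $\rho_i=\operatorname{ad}X_i|_{\mathfrak r}$, and let $\rho_i^\dagger$ be its adjoint with respect to $b$.

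**Lemma 4.** *$F_\varepsilon$ extends real-analytically across $\varepsilon=0$, jointly in all variables, and*
$$F_0=f(C,\Phi)+\log\operatorname{Det}b-\tfrac12\operatorname{Tr}b-\tfrac14\sum_i\|\rho_i+\rho_i^\dagger\|_b^2-\tfrac14\sum_{i,j}|\partial\xi(X_i,X_j)|_b^2+\kappa k. \tag{6}$$
*Here, with $s_{\mathfrak k}$ denoting scalar curvature on the group with Lie algebra $\mathfrak k$,*
$$f(C,\Phi)=s_{\mathfrak k}(C^{-1})-\log\operatorname{Det}C+\tfrac12|\Phi|^2-\tfrac14\sum_i|[X_i,\Phi]|^2. \tag{7}$$

*Proof.* Let $Y_j$ be a $b$-orthonormal basis of $\mathfrak r$. The vectors $\varepsilon^{-1}OX_i$ and $OY_j$ form an $A$-orthonormal basis. Put $[X,Y]_\varepsilon=O^{-1}[OX,OY]$. Formula (2) gives
$$
\begin{aligned}
\varepsilon^2s(A)={}&-\tfrac12\sum_i\operatorname{Kill}_{\mathfrak n}(OX_i,OX_i)-\tfrac14\sum_{i,j}\big|[X_i,X_j]_\varepsilon^{\mathfrak k}\big|^2_{C^{-1}}\\
&-\tfrac14\sum_{i,j}\big|\varepsilon^{-1}[X_i,X_j]_\varepsilon^{\mathfrak r}\big|_b^2-\tfrac12\sum_{i,j}\big|[X_i,Y_j]^{\mathfrak r}_\varepsilon\big|_b^2+\varepsilon^2\cdot(\text{analytic}).
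\end{aligned}
$$
As $\mathfrak k$ is a subalgebra, $[X_i,X_j]^{\mathfrak r}_\varepsilon=\varepsilon\,\partial\xi(X_i,X_j)+O(\varepsilon^2)$. So the right side is analytic. Its value at $\varepsilon=0$ is
$$s_{\mathfrak k}(C^{-1})-\tfrac12\sum_i\operatorname{Tr}(\rho_i^2+\rho_i^\dagger\rho_i)-\tfrac14\sum_{i,j}|\partial\xi(X_i,X_j)|_b^2,$$
and $\operatorname{Tr}(\rho_i^2+\rho_i^\dagger\rho_i)=\frac12\|\rho_i+\rho_i^\dagger\|_b^2$.

Next, $M_B=2\cosh(\varepsilon\operatorname{ad}\Phi)-2$. Both $\varepsilon^{-2}M_B$ and $\varepsilon^2A^{-1}$ are therefore analytic. At $\varepsilon=0$,
$$\operatorname{Tr}(A^{-1}M_B)=\sum_iQ(X_i,[\Phi,[\Phi,X_i]])=\tfrac12\sum_i|[X_i,\Phi]|^2 .$$

The terms $\varepsilon^{-2}\operatorname{tr}(e^{-\varepsilon\Phi}+\varepsilon\Phi-1)$, $\operatorname{Tr}(AN_B)$ and $\operatorname{tr}B^{-1}$ are analytic, with values $\frac12|\Phi|^2$, $\operatorname{Tr}b$ and $k$ at $\varepsilon=0$. Finally,
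$$\log\operatorname{Det}A=2(\dim\mathfrak k)\log\varepsilon-\log\operatorname{Det}C+\log\operatorname{Det}b. \qquad ∎$$

### 4.2. A nondegenerate critical point of the limit

Put $\sigma_{ij}=1_V\otimes(z_iz_j^T+z_jz_i^T)\in\mathcal H$.

**Lemma 5.** *The function $f$ has a nondegenerate critical point at*
$$C_*=\tfrac23\sum_{\alpha,\mu}X_{\alpha\mu}\otimes X_{\alpha\mu},\qquad \Phi_*=\frac1{2\sqrt q}\,\sigma_{01}+\sigma_{12}.$$

*Proof.* **The variable $C$.** Every element of $\mathcal A$ commutes with $\operatorname{Aut}\mathbb H$. This group fixes $\mathfrak k_0$ and rotates the index $\mu$ simultaneously in all the $\mathfrak k_e$.

The $\mathfrak k_0$-block of $\chi\otimes\zeta$ vanishes, because $\langle I_\mu e,e\rangle=0$. The $\mathfrak k_0$-block of a $\Lambda$-invariant tensor is scalar, because $L$ acts on $\mathfrak k_0$ as $SO(3)$. Hence
$$C=\sum_{\alpha,\beta,\mu}c_{\alpha\beta}\,X_{\alpha\mu}\otimes X_{\beta\mu}$$
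for a symmetric matrix $c$.

The entry $c_{ee}$ does not depend on $e\in E$, since $E$ lies in one $L$-orbit and $\chi(e,e,e,e)=1$. Thus
$$c=\operatorname{diag}(c_0,c_1,\dots,c_1)+h,$$
where $c_0,c_1$ are independent variables and $h$ ranges over a linear space of symmetric matrices with zero diagonal. Formula (2) gives, up to an additive constant,
$$s_{\mathfrak k}(C^{-1})-\log\operatorname{Det}C=12\sum_\alpha c_{\alpha\alpha}-6\sum_{\alpha,\beta}(c^{-1})_{\alpha\beta}\,c_{\alpha\beta}^2-3\log\det c. \tag{8}$$

**The variable $\Phi$.** The elements of $\mathcal H$ are the matrices $(1_V\otimes\varphi)\oplus\varphi'$, where $\varphi,\varphi'$ are real symmetric and $\varphi$ commutes with $\operatorname{Aut}\mathbb H$. Let
$$\Delta_0=-\sum_\mu(\operatorname{ad}X_{0\mu})^2,\qquad \Delta_1=-\sum_{e,\mu}(\operatorname{ad}X_{e\mu})^2 .$$
Then $\mathcal H$ is the orthogonal sum of the following joint eigenspaces.

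| Spanned by | $\Delta_0$ | $\Delta_1$ |
|---|---|---|
| $\sigma_{01}$ | 3 | 0 |
| $\sigma_{12}$ | 0 | 3 |
| $\sigma_{02}$ | 3 | 3 |
| $1_V\otimes(4z_2z_2^T-1_{\mathbb H})$ | 0 | 8 |
| $\sigma_{00},\ \sigma_{11},\ 1_V\otimes1_{\mathbb H}$, and all $\varphi'$ | 0 | 0 |

The entries 3 come from $\sum I_\mu^2=-3$ on $V$ and $\sum J_\mu^2=-3$ on $\mathbb H$. The entry 8 also uses $\sum J_\mu\varphi J_\mu=\varphi$ for traceless symmetric $\varphi$ on $\mathbb H$.

Write $\Phi=x\sigma_{01}+y\sigma_{12}+\Psi$, with $\Psi$ in the sum of the last three spaces. We have $|\sigma_{01}|^2=|\sigma_{12}|^2=8q$. At $h=0$, up to a constant,
$$
\begin{aligned}
f={}&6c_0-3\log c_0+2q(2-3c_0)x^2\\
&+4q(6c_1-3\log c_1)+2q(2-3c_1)y^2\\
&+\tfrac14\big\langle(2-c_0\Delta_0-c_1\Delta_1)\Psi,\Psi\big\rangle .
\end{aligned}
$$
This function is critical at $c_0=c_1=\frac23$, $x=\frac1{2\sqrt q}$, $y=1$, $\Psi=0$.

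Its Hessian there is block diagonal. The blocks in $(c_0,x)$ and $(c_1,y)$ are
$$\begin{pmatrix}27/4&-6\sqrt q\\-6\sqrt q&0\end{pmatrix},\qquad\begin{pmatrix}27q&-12q\\-12q&0\end{pmatrix}.$$
On the $\Psi$-space, $2-\frac23(\Delta_0+\Delta_1)$ has eigenvalues $-2$, $-\frac{10}3$ and $2$. All three blocks are invertible.

**The dependence on $h$.** For $\alpha\ne\beta$, the operator $\operatorname{ad}X_{\alpha\mu}\operatorname{ad}X_{\beta\mu}$ on Hermitian matrices is symmetric. It annihilates $\sigma_{01}$ and $\sigma_{12}$, since each of these is a sum of matrices commuting with all but one of the factors of $\mathfrak k$. The contribution of $h$ to the last term of (7) is therefore $O(|h||\Psi|^2)$.

The expression (8) has no term linear in $h$, for any $c_0,c_1$. At $c_0=c_1=\frac23$, its quadratic term is
$$\Big(-6\cdot\tfrac32+\tfrac32\cdot\tfrac94\Big)\sum_{\alpha,\beta}h_{\alpha\beta}^2=-\tfrac{45}8\sum_{\alpha,\beta}h_{\alpha\beta}^2 .$$
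So the point is also critical in $h$, and $h$ contributes a separate negative definite block to the Hessian. ∎

### 4.3. Passing to finite $n$

The function (6) is degenerate in the directions $\xi=\partial Y$, which come from the action (3). We remove them by passing to a slice.

The $Q$-adjoint of $\partial:\mathfrak r\to\operatorname{Hom}(\mathfrak k,\mathfrak r)$ is
$$\partial^*\xi=-\sum_i[U_i,\xi U_i],$$
where $U_i$ is a $Q$-orthonormal basis of $\mathfrak k$. Up to a constant, this is a difference of two contractions of the 4-tensor $\xi$ with the metric of $W$. By Lemma 2(b), $\partial^*$ maps $\mathcal X$ into $\mathfrak r\cap\mathfrak n^\Lambda$, and $\partial^*\xi$ is unchanged by $\iota$.

Conversely, $\partial Y=-(\operatorname{ad}Y)P\in\mathcal X$ for $Y\in\mathfrak r\cap\mathfrak n^\Lambda$. Hence
$$\mathcal X=\mathcal X_0\oplus\partial(\mathfrak r\cap\mathfrak n^\Lambda),\qquad \mathcal X_0:=\mathcal X\cap\ker\partial^*. \tag{9}$$

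**Proposition 6.** *For all small $\varepsilon>0$, the function $F|_{\mathcal M_R}$ has a critical point of the form (5) with $\xi\in\mathcal X_0$. As $\varepsilon\to0$, its coordinates $(C,\Phi,b,\xi)$ tend to $(C_*,\Phi_*,2,0)$.*

*Proof.* Restrict $F_\varepsilon$ to $\xi\in\mathcal X_0$. In (6), the quantities $\rho_i+\rho_i^\dagger$ and $\partial\xi$ vanish at $(b,\xi)=(2,0)$, for every $C$. The function $\log\operatorname{Det}b-\frac12\operatorname{Tr}b$ has a nondegenerate maximum at $b=2$. So $(C_*,\Phi_*,2,0)$ is critical for $F_0$, and the Hessian splits into three blocks.

- The $(C,\Phi)$-block is invertible by Lemma 5.
- The $b$-block is negative definite.
- The $\xi$-block is negative definite. Indeed, if $\partial\xi=0$, then $\xi=\partial Y$ by Whitehead's lemma $H^1(\mathfrak k,\mathfrak r)=0$. Together with $\partial^*\xi=0$, this forces $\xi=0$.

The implicit function theorem now gives critical points of $F_\varepsilon$ on the slice $\xi\in\mathcal X_0$, with the stated limit. It remains to show that they are critical on all of $\mathcal M_R$.

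The orthogonal projections in $\mathcal A$ near $P$ form a manifold with chart
$$\eta\mapsto P(\eta)=e^{\eta-\eta^T}Pe^{\eta^T-\eta},\qquad\eta\in\mathcal X .$$
The inverse chart is given by $2(\eta-\eta^T)=\log\big((2P(\eta)-1)(2P-1)\big)$.

For small $\varepsilon$, the eigenvalues of our solution $A$ are close to $0$ or to $2$. For nearby metrics, let $\pi(A)\in\mathcal A$ be the spectral projection for the eigenvalues below $1$. The equation $\pi(A)=P(\varepsilon\xi)$ determines $\xi$, and then (5) determines $C$, $b$ and $\Phi$. Thus (5), with $\xi\in\mathcal X$, is a coordinate system on $\mathcal M_R$ near the solution.

Let $\Gamma\subset \mathrm U_k$ be the centralizer of $\Lambda$; its Lie algebra is $\mathfrak n^\Lambda$. Under (3), it preserves $\mathcal M_R$ and $F$, and $\pi$ is equivariant. By (9), its orbits on projections are transverse to $\{P(\eta):\eta\in\mathcal X_0\}$ at $P$, and hence near $P$.

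So every tangent vector to $\mathcal M_R$ at the solution is the sum of a vector tangent to the $\Gamma$-orbit and a vector tangent to the slice. The differential $dF$ vanishes on both. ∎

## 5. Proof of the Theorem

### 5.1. The family

Take $n$ large and put $\varepsilon=(d(n-k))^{-1/2}$. Apply Proposition 6 for one parameter value $R^0$, obtaining $(A,B)$. For any $R$, let $A_R=\iota A\in\mathcal A_R$, and set
$$g_R=g_{A_R,B}.$$

By Proposition 3 and Lemma 1, $\operatorname{Ric}(g_R)=m\,g_R$. The $A_R$ all have the same spectrum, so the volumes agree. Also $A_R=T+\chi_R\otimes\zeta$ with $T$ and $\zeta$ fixed, so $g_R$ is polynomial in the entries of $R$.

The metric $g_R$ has the form (5) relative to the subalgebra $\mathfrak k_R$. Its coordinate $\xi_R=\iota\xi$ satisfies $\partial^*\xi_R=0$, and its norm does not depend on $R$. The matrix
$$\Phi=x\sigma_{01}+y\sigma_{12}+\Psi$$
is the same for all $R$. For large $n$ it is close to $\Phi_*$, so $xy\ne0$.

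### 5.2. Equivalence under $\mathrm U_k$

**Lemma 7.** *For large $n$ and each $R$, only finitely many $R'$ have $(A_{R'},B)$ in the $\mathrm U_k$-orbit of $(A_R,B)$.*

*Proof.* Suppose $u\cdot(A_R,B)=(A_{R'},B)$. Then $u$ commutes with $\Phi$.

**Step 1: $\operatorname{Ad}_u\mathfrak k_R=\mathfrak k_{R'}$.** All the subalgebras $\mathfrak k_R$ lie in one $\mathrm U_k$-orbit $\mathcal O$ in the Grassmannian of $\mathfrak n$. To see this, take an orthogonal map of $V$ carrying $E_R$ to $E_{R'}$. Let it act on $V\otimes\mathbb H$, and extend it by the identity on the complement.

The tangent space of $\mathcal O$ at $\mathfrak k_R$ is $\partial\mathfrak r$, so $\xi_R$ is normal to $\mathcal O$. The image of $\pi(A_R)$ is the endpoint of the geodesic starting at $\mathfrak k_R$ with velocity $\varepsilon\xi_R$.

By the tubular neighbourhood theorem, $\mathfrak k_R$ is the unique point of the compact submanifold $\mathcal O$ nearest to this endpoint. This holds for small $\varepsilon$, uniformly in $R$. Since $\mathrm U_k$ acts isometrically on the Grassmannian, the claim follows.

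**Step 2: $u$ matches the two bases.** The map $\operatorname{Ad}_u$ carries simple ideals to simple ideals. The support of $\mathfrak k_0$ in $\mathbb K^k$ has dimension $4q>4$, while that of each $\mathfrak k_e$ has dimension $4$. Hence $\operatorname{Ad}_u$ preserves $\mathfrak k_0$ and sends $\mathfrak k_e$ to $\mathfrak k_{e'}$, for some bijection $e\mapsto e'$ from $E_R$ to $E_{R'}$.

Let $\Pi_0$ and $\Pi_e$ be the projections onto these supports. Let $\Pi_1$ be the projection onto the common kernel of $\mathfrak k_R$, which is independent of $R$. Then $u$ commutes with $\Pi_0$ and $\Pi_1$, and $u\Pi_eu^{-1}=\Pi_{e'}$. We have
$$\Pi_0\Phi\,\Pi_1\Phi\,\Pi_e=xy\;ee^T\otimes z_0z_2^T .$$
Multiplying this matrix by its adjoint gives $x^2y^2p_e$, where $p_e=ee^T\otimes z_0z_0^T$. Since $xy\neq0$, we conclude that $up_eu^{-1}=p_{e'}$.

**Step 3: recovering $R$.** For $v=\sum v_\mu\mathbf i_\mu\in\operatorname{Im}\mathbb H$, let $X_v=\sum v_\mu X_{0\mu}$. There is $r\in O(3)$ with $\operatorname{Ad}_uX_v=X_{rv}$.

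For $e_1,e_2\in E_R$ we have $|p_{e_2}X_vp_{e_1}|=|\langle e_1v,e_2\rangle|$. This vanishes unless $e_1,e_2$ are distinct and lie in the same $V_a$. In that case it equals $|\langle v,\bar e_1e_2\rangle|$. The nonzero functions of $v$ obtained in this way are exactly the functions $|\langle v,w\rangle|$, with $w$ in the finite set
$$\Sigma_R=\{\pm R_a\mathbf i_\mu:\ 1\le a\le q,\ 1\le\mu\le3\}.$$
By Step 2, $r\Sigma_R=\Sigma_{R'}$.

Since $R'_1=1$, each $r^{-1}\mathbf i_\mu$ lies in $\Sigma_R$. This leaves finitely many possibilities for $r$. For each of them, the conditions $R'_a\mathbf i_\mu\in r\Sigma_R$ leave finitely many possibilities for $R'$. ∎

### 5.3. Arbitrary isometries

We use a standard fact: a compact connected semisimple group $G$ has only finitely many conjugacy classes of homomorphisms into a given compact Lie group $I$. Indeed, the Lie algebra homomorphisms $\mathfrak g\to\mathfrak i$ form a real algebraic set, which has finitely many connected components. Each $I$-orbit in this set is open, because $H^1(\mathfrak g,\mathfrak i)=0$ [NR].

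Fix $R$, and let $I$ be the compact isometry group of $g_R$. Suppose that there are isometries
$$\phi_j:(V_k(\mathbb K^n),g_{R^j})\to(V_k(\mathbb K^n),g_R)$$
for infinitely many distinct parameters $R^j$. Each gives a homomorphism $\gamma\mapsto\phi_j\gamma\phi_j^{-1}$ from $G$ to $I$.

After passing to a subsequence and composing the $\phi_j$ with elements of $I$, we may assume that these homomorphisms coincide. Then $\phi_j^{-1}\phi_1$ is a $G$-equivariant isometry from $g_{R^1}$ to $g_{R^j}$.

A $G$-equivariant diffeomorphism sends the standard frame to a frame fixed by the same isotropy group. As $l\ge2$, such a frame lies in $\mathbb K^k$. The diffeomorphism is therefore right multiplication by an element of $\mathrm U_k$.

Thus all the $(A_{R^j},B)$ lie in a single orbit of (3), contradicting Lemma 7. This completes the proof of the Theorem. ∎
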